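\documentclass{llncs}

\usepackage{amssymb}
\usepackage{amsmath}

\newcommand{\med}{\mathrm{med}}
\newcommand{\bid}{\mathit{bid}}
\newcommand{\bulk}{\mathit{bulk}}
\newcommand{\ver}{\mathit{ver}}
\newcommand{\lar}{\leftarrow}
\newcommand{\vph}{\varphi}

\begin{document}

\pagestyle{plain}

\title{Monotone circuits of size $o(n\log n)$ for majority and
cardinality atoms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}

\maketitle

\begin{abstract}
We study monotone circuits for {\em monotone cardinality atoms} $kX$,
that is, for threshold functions of $n=|X|$ variables. Since 1983, the
smallest known monotone circuits for majority have been those of size
$O(n\log n)$ obtained from sorting networks, and it has been open
whether this order is optimal. We show that it is not. Our main results
are that (1) every threshold function, majority included, has a
monotone circuit of size $O(n(\log\log n)^3)$, (2) for a threshold
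$k\geq 4$, size $O(n(\log\log k)^3)$ suffices, in place of the known
$O(n\log k)$, and (3) the same bounds hold for definitions of
cardinality atoms by normal Horn programs.
\end{abstract}

\section{Introduction}\label{intro}

We study the cost of evaluating a {\em monotone cardinality atom} ({\em
mc-atom}) without the help of negation. Following Marek, Niemel\"a and
Truszczy\'nski \cite{mnt04}, we write an mc-atom as $kX$. It holds when
$k$ or more members of the finite set $X$ are true. If $|X|=n$, this is
the $k$-th threshold function of $n$ variables, and for
$k=\lceil n/2\rceil$ it is majority. Our measure of cost is the number
of gates in a monotone circuit. The question is a classical one in
circuit complexity \cite{weg87,dun88}. It also arises in answer-set
programming, where cardinality constraints are compiled into normal
clauses \cite{bj13,bgj14}.

With negation, $O(n)$ gates suffice \cite{mp75}. Without it, the best
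bounds come from the sorting network of Ajtai, Koml\'os and Szemer\'edi
\cite{aks83}. They are $O(n\log n)$ for majority and $O(n\log k)$ for
threshold $k$ \cite{koc89}. For fixed $k$, Sergeev \cite{ser21} obtained
$2n\log_2k+o(n)$. Two results suggest that this is the right order. A
comparator network that selects the $k$ largest of $n$ items has at
least $(n-k)\lceil\log_2(k+1)\rceil$ comparators \cite{ale69}, and a
monotone circuit for all $n$ thresholds together has $\Omega(n\log n)$
gates \cite{ls74}. For a single threshold, however, the published lower
bounds are linear \cite{weg87,dun88,ser21}, and it has remained open
whether majority needs $\Omega(n\log n)$ monotone gates.

In the paper, we answer this question in the negative. We show that
every mc-atom over $n$ atoms has a monotone circuit of size
$O(n(\log\log n)^3)$, and that for $k\geq4$ the atom $kX$ has one of
size $O(n(\log\log k)^3)$. The circuits are correct on all inputs.

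Our point of view resembles that of \cite{mnt04}, although we need none of
the theorems proved there. In that work, mc-atoms are the conclusions of
rules as well as their premises, and derivations are nondeterministic.
Monotonicity keeps the choices from interfering with each other, so that
a Horn program has many derivable models and yet a largest one. Our
circuits are organized in the same way. Every wire asserts a lower bound
on a cardinality. Where a circuit with negation would test which of
several cases holds, we follow all of them. We make sure that each case
derives only true bounds and that some case derives the exact one, and
we keep the largest result.

The construction cuts a sparse input into groups. Groups with few ones
are counted recursively. The remaining groups are rare, so many groups
can share one expensive sorter. In a monotone circuit, however, a
connection that is open for some input stays open for all larger inputs.
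A shared sorter therefore needs many fresh {\em versions}, and wiring
each group to each version costs as much as sorting the group. Our main
tool moves a number to the shared sorter and back much more cheaply, at
the price of an additive error. We then arrange for the errors to be
made of ones taken from the input, each used exactly once. Thus, the
total count is not affected.

Several ingredients are borrowed. Averaging along an expander goes back
to \cite{aks83}, and we compare rounded averaging with real averaging as
in \cite{rsw98}. Sparse inputs are compacted, with the use of negation,
in \cite{pip96,als21}. We give each group two locations in a random
graph, as in cuckoo hashing \cite{pr04}, and we use lines over finite
fields as superimposed codes \cite{ks64}. Versions are related to the
observation of Berkowitz \cite{ber82} that negation can be simulated
once a count is known. To our knowledge, the transfer circuits of
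Section \ref{selectors} and the accounting of Section \ref{balancing}
are new.

\section{Counters}\label{counters}

A {\em circuit} is an acyclic network of binary AND and OR gates over
input variables and the constants 0 and 1. Its {\em size} is the number
of gates. A {\em wire} is a variable, a constant or the output of a
gate, and it can be used any number of times. We write $|x|$ for the
number of ones in $x$ and $\med$ for the median of three numbers.
Logarithms are binary.

\begin{definition}
A {\em counter} of {\em width} $\omega$ is a sequence of wires
$y_1,\ldots,y_\omega$ such that $y_1\geq\ldots\geq y_\omega$ on every
input. Its {\em value} is $y=y_1+\ldots+y_\omega$.
\end{definition}

The wire $y_i$ asserts that $y\geq i$. For instance, the mc-atoms
$1X,\ldots,nX$ form a counter, and so does any single wire. We use one
symbol for a counter and its value. All our circuits are built from the
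following operations.

\begin{proposition}\label{ops}
\begin{enumerate}
\item If $y$ is a counter of width $\omega$ and
$f\colon\mathbb{N}\to\mathbb{N}$ is nondecreasing, then $f(y)$ is a
counter of width $f(\omega)$, and it costs no gates.
\item The minimum, maximum and median of at most three counters of width
$\omega$ cost $O(\omega)$ gates.
\item The sum of any number of counters of total width $\omega\geq2$
costs $O(\omega\log\omega)$ gates.
\end{enumerate}
\end{proposition}
\begin{proof}
The statement $f(y)\geq i$ is a constant or is equivalent to a wire of
$y$. Minima and maxima are taken wire by wire. For (3), we sort all the
wires. By \cite{aks83}, $\omega$ items can be sorted by
$O(\omega\log\omega)$ comparators, and on bits a comparator is one AND
gate and one OR gate. \qed
\end{proof}

We use part (1) in three ways without further comment. First, if a
counter $y$ is at most $c$ on all inputs about which we make a claim, we
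replace it by $\min(y,c)$, which has width $c$. Second, we may subtract
a constant from a counter, with negative results replaced by 0. Third,
we may split $y$ into $d$ {\em shares} $\lfloor(y+i)/d\rfloor$,
$0\leq i<d$. The shares sum to $y$, and each is $\lfloor y/d\rfloor$ or
$\lceil y/d\rceil$.

From now on, $\ell$ is a power of 2 with $\ell\geq\ell_0$, where
$\ell_0$ is a sufficiently large fixed power of 2. It will be an upper
bound on $\log n$. We set
\[
J=\ell^2,\qquad N=\ell^3,\qquad w=\ell^{80}.
\]
All constants in the $O$-notation are absolute. A sum of total width
$\omega\leq\ell^{O(1)}$ is {\em short} and costs $O(\omega\log\ell)$
gates. All our other sums have total width $\omega\leq2^{O(\ell)}$. We
call them {\em long}, and they cost $O(\omega\ell)$ gates.

Our first result says that ones can be spread almost evenly at a low
cost.

\begin{proposition}\label{smooth}
Let $n\geq w$ be a power of $4$ and let $q=n/w$. A circuit of size
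$O(n\log^2\ell)$ maps $x\in\{0,1\}^n$ to counters $v_1,\ldots,v_q$ of
width $w$ such that
\[
\sum_i v_i=|x|\qquad\mbox{and}\qquad
\sum_i\bigl|v_i-|x|/q\bigr|\leq n/\ell^{27}.
\]
\end{proposition}
\begin{proof}
The number $q$ is a square. Hence, there is an 8-regular multigraph on
$q$ vertices whose adjacency matrix has norm at most $5\sqrt2$ on
vectors with sum zero (\cite{gg81}; see \cite[Section 8]{hlw06}). We
start with the sums of $q$ disjoint blocks of $w$ inputs, one for each
vertex. In a step, every vertex splits its counter into 8 shares, sends
them along its edges, and adds the shares it receives. A step preserves
the total and the width $w$, and costs $O(n\log\ell)$ gates. In each
coordinate it differs from exact averaging by at most 8.

After $d$ steps, the Euclidean distance from the constant vector
$|x|/q$ is thus at most $((5\sqrt2/8)^dw+8d)\sqrt q$. By the
Cauchy--Schwarz inequality, the sum in the assertion is at most
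$((5\sqrt2/8)^d+8d/w)\,n$. Some $d=O(\log\ell)$ suffices. \qed
\end{proof}

\section{Selectors and clocks}\label{selectors}

In this section, $A$ is a set of $N$ elements that share one device. We
show how to move a counter from one of them to the device, and back.

\begin{definition}
A {\em selector} on $A$ consists of counters $j$ and $p_a$, $a\in A$,
such that $j<J$, every $p_a$ equals $j$ or $j+1$, and $p_a=j+1$ for at
most one $a$. If there is such an $a$, we call it {\em selected} and
denote it by $*$. We call $j$ the {\em version}.
\end{definition}

Every circuit in this section receives a selector among its inputs. The
version and the selected element depend on the input. Suppose that some
element is selected, and that the counters $y_a$, $a\in A$, differ from
each other by at most $d$. Then
\begin{equation}\label{switch}
\max_{a\in A}\,(y_a+dp_a)-d=y_*+dj .
\end{equation}
This way of reading $y_*$ adds $dJ$ to the width of every $y_a$. So it
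is cheap when the counters are close to each other, or when they are
narrow. Our next result applies it to a whole list of counters.

\begin{proposition}\label{mix}
Let ${\cal P}$ be a partition of $A$ and let
$dJ\leq\omega\leq\ell^{O(1)}$. Let $z_{a,b}\leq\omega$ and $y_a^r$,
where $a,b\in A$ and $0\leq r<R$, be counters such that
$|y_a^r-z_{a,b}|\leq d$ for all $a,b,r$. With
$O((N+R)N\omega\log\ell)$ gates we can compute counters $Y^r_B$,
$B\in{\cal P}$, of width $O(|B|\omega)$ such that, whenever $*\in B$,
\[
Y_B^r=y^r_*+\sum_{a\in B\setminus\{*\}}z_{a,*}+4d|B|j .
\]
\end{proposition}
\begin{proof}
For a fixed $a$, the counters $z_{a,b}$ differ by at most $2d$. By
(\ref{switch}), we obtain all counters $z'_a=z_{a,*}+2dj$ with $N^2$
short sums of width $O(\omega)$. For all $a$ and $r$, we then form
\[
\max(y_a^r+2dj+2dp_a,\ z'_a+2dj+d).
\]
This counter equals $y_*^r+4dj+2d$ if $a=*$, and $z_{a,*}+4dj+d$
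otherwise. We sum over $a\in B$ and subtract $(|B|+1)d$. For each $r$,
these are short sums of total width $O(N\omega)$. \qed
\end{proof}

To deal with counters that are not close to each other, we cut them into
pieces. Let $L$ be a positive integer. For an integer $\nu$, the
$\nu$-th {\em window} is the interval $(\nu L,(\nu+2)L]$. Let $R\geq2$
be a power of 2. By $P_{R,r}(u)$ we denote the number of integers in
$(0,u]$ that lie in a window with $\nu\equiv r\pmod R$. These windows
are pairwise disjoint. So $P_{R,r}$ is nondecreasing, $P_{2,r}(u)=u$,
and
\begin{equation}\label{piece}
P_{R,r}(u+RL)=P_{R,r}(u)+2L,\qquad |P_{R,r}(u)-2u/R|\leq2L .
\end{equation}

\begin{definition}
An integer $\hat u\geq0$ is an {\em estimate} of $u$ if
$\hat u\leq u\leq\hat u+L$. Given such an estimate and an integer
$\Delta\geq0$, we say that counters $Z_0,\ldots,Z_{R-1}$ {\em
$R$-represent} the pair $(u,\Delta)$ if $Z_r\leq P_{R,r}(u)+\Delta$ for
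every $r$, with equality for $r\equiv\lfloor\hat u/L\rfloor\pmod R$.
\end{definition}

Each $r$ is a guess about the window that contains $u$. A wrong guess
still gives a true lower bound, so we can combine the guesses by taking
their maximum. In this way the error $\Delta$ is counted once. Had we
added the pieces, it would have been counted $R$ times.

\begin{proposition}\label{merge}
Let $Z_0,\ldots,Z_{R-1}$ $R$-represent $(u,\Delta)$.
\begin{enumerate}
\item Let $R'$ be a power of $2$ with $2\leq R'\leq R$, and let
$Q_r=P_{R',r}-P_{R,r}$. If $Y_r=Q_r(\hat u)+\Delta'$ for all $r$, where
$\Delta'\geq0$, then the counters
\[
Z'_{r'}=\max\{Z_r+Y_r\colon r\equiv r'\ (\mathrm{mod}\ R')\}
\]
$R'$-represent $(u,\Delta+\Delta')$.
\item Let $\hat u$ be given as a counter. If $u\leq u_0$,
$\Delta\leq\Delta_0$, $RL\leq u_0$ and $u_0,\Delta_0\leq\ell^{O(1)}$,
then $O((u_0\log\ell+R\Delta_0)\log\ell)$ gates suffice to compute
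$u+\Delta$.
\end{enumerate}
\end{proposition}
\begin{proof}
(1) The number $Q_r(u)$ counts the members of a fixed set in $(0,u]$, so
$Q_r$ is nondecreasing. Hence, $Z_r+Y_r\leq P_{R',r}(u)+\Delta+\Delta'$.
Let $\nu=\lfloor\hat u/L\rfloor$ and $r\equiv\nu\pmod R$. The interval
$(\hat u,u]$ lies in the $\nu$-th window, which contributes nothing to
$Q_r$. So $Q_r(\hat u)=Q_r(u)$, and we have equality for this $r$.

(2) We halve the modulus by (1), with $\Delta'=0$, until it is 2. The
maximum of the last two counters is $u+\Delta$. There are $O(\log\ell)$
steps. By (\ref{piece}), the step that starts from modulus $M$ takes $M$
short sums of width $O(u_0/M+\Delta_0)$. \qed
\end{proof}

The errors in our transfers will consist of narrow counters that follow
the wide ones at a slower pace. For the rest of the section, $F$ is
$\ell^{21}$ or $\ell^{34}$, and
\[
L=w/(F\ell^9).
\]

\begin{definition}
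A counter $\kappa$ is an {\em $F$-clock} for an integer $u\in[0,2w]$ if
$|u-F\kappa|\leq L/2$.
\end{definition}

If $\kappa$ is an $F$-clock for $u$, then $\kappa\leq3w/F$ and the
counter $F\kappa-L/2$ is an estimate of $u$. Every element $a$ will have
a separate clock $\kappa_{a,b}$ for each $b\in A$. We can now move the
selected counter to the device. A direct use of (\ref{switch}) would
take on the order of $NJw$ gates.

\begin{proposition}\label{gather}
Let $u_a\leq w$, $a\in A$, be counters, and let each $\kappa_{a,b}$ be
an $F$-clock for $u_a$. With $O(Nw\log\ell)$ gates we can compute a
counter that, whenever some element is selected, equals
\[
u_*+\sum_{a\in A}\kappa_{a,*}+3wj .
\]
\end{proposition}
\begin{proof}
Let $R=2F$. By (\ref{piece}), $|P_{R,r}(u_a)-\kappa_{a,b}|\leq3L$. We
apply Proposition \ref{mix} with $y_a^r=P_{R,r}(u_a)$,
$z_{a,b}=\kappa_{a,b}$, $d=3L$, $\omega=3w/F$ and ${\cal P}=\{A\}$. To
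each of the $R$ results we add $(2w/F)j$. Since $J\leq N\leq F$, all
this costs $O(Nw\log\ell)$ gates. The number $RL=2w/\ell^9$ divides
$2w$. So, by (\ref{piece}), the $r$-th result is $P_{R,r}(u)+\Delta$,
where
\[
u=u_*+2wj\leq2wJ,\qquad
\Delta=\sum_{a\neq*}\kappa_{a,*}+12LNj=O(Nw/F).
\]
By (\ref{switch}), we compute $c=\kappa_{*,*}+(2w/F)j$ from the counters
$\kappa_{a,a}$, with $N$ short sums of width $O(Jw/F)$. As
$|u-Fc|\leq L/2$, the counter $Fc-L/2$ is an estimate of $u$.
Proposition \ref{merge}(2) now yields $u+\Delta$ with
$O((Jw\log\ell+Nw)\log\ell)=O(Nw\log\ell)$ gates. In $u+\Delta+c$, the
coefficient of $j$ is $2w+12LN+2w/F\leq3w$. We add the missing multiple
of $j$. \qed
\end{proof}

The way back is harder, as there are $N$ possible recipients. We
approach the selected one in stages. At each stage we halve the set of
recipients and divide the number of guesses by four.

\begin{proposition}\label{scatter}
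Let $u_a\in[0,2w]$, $a\in A$, be integers, and let each $\kappa_{a,b}$
be an $F$-clock for $u_a$. Let $S$ be a counter that equals $u_*+4wj$
whenever some element is selected. From $S$, the clocks and the selector
we can compute, with $O(Nw\log^2\ell)$ gates, counters $E_b$, $b\in A$,
such that
\[
E_b\leq u_b+\sum_{a\in A}\kappa_{a,b}+(w/F)j,
\]
with equality if $b$ is selected.
\end{proposition}
\begin{proof}
Let $h=\log N$ and $R_i=2F\cdot4^{h-i}$, for $0\leq i\leq h$. Thus,
$R_0=2F\ell^6$ and $R_0L=2w/\ell^3$. We fix partitions ${\cal P}_i$ of
$A$ into $2^i$ blocks of equal size, each refining the previous one, and
write $B_i(b)$ for the block of ${\cal P}_i$ that contains $b$. We use
the estimates $\hat u_a=F\kappa_{a,a}-L/2$. For $1\leq i\leq h$, let
\[
f_i(\kappa)=\lfloor\kappa/4^{h-i}\rfloor-\lfloor\kappa/4^{h-i+1}\rfloor .
\]
The functions $f_i$ count the members of pairwise disjoint sets in
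$(0,\kappa]$. So they are nondecreasing, and so is $\kappa$ minus the
sum of any subfamily of them.

For every $B\in{\cal P}_i$ we will build $R_i$ counters that, whenever
$*\in B$, $R_i$-represent $(u_*,\Delta_i)$. Here $\Delta_0=(8w/R_0)j$
and
\[
\Delta_i=\Delta_{i-1}+\sum_{a\in B_i(*)\setminus\{*\}}f_i(\kappa_{a,*})
+20L(N/2^i)j .
\]
For $i=0$, we take the counters $P_{R_0,r}(S)$. They have the required
values by (\ref{piece}), because $R_0L$ divides $4w$.

Let $i\geq1$, $Q_r=P_{R_i,r}-P_{R_{i-1},r}$ and
$\theta=4^{i-h}-4^{i-h-1}\leq1$. We have
\[
|Q_r(\hat u_a)-\theta\hat u_a/F|\leq4L,\quad
|\hat u_a/F-\kappa_{a,b}|\leq\frac{3L}{2F},\quad
|\theta\kappa_{a,b}-f_i(\kappa_{a,b})|\leq1 .
\]
It follows that $|Q_r(\hat u_a)-f_i(\kappa_{a,b})|\leq5L$. Moreover,
$f_i(\kappa_{a,b})\leq7w/R_i$ and $5LJ\leq w/R_0$. So Proposition
\ref{mix} applies with $y_a^r=Q_r(\hat u_a)$,
$z_{a,b}=f_i(\kappa_{a,b})$, $d=5L$, $\omega=7w/R_i$, $R=R_{i-1}$ and
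${\cal P}={\cal P}_i$. Since $N\leq R_{i-1}=4R_i$, it costs
$O(Nw\log\ell)$ gates. If $*\in B$, it gives
$Y_B^r=Q_r(\hat u_*)+\Delta_i-\Delta_{i-1}$. We obtain the counters of
$B$ by Proposition \ref{merge}(1), from the $Y_B^r$ and the counters of
the block of ${\cal P}_{i-1}$ that contains $B$.

We now bound the cost of the last step. We have $\Delta_0\leq8Nw/R_0$
and
\[
\Delta_i-\Delta_{i-1}=O((N/2^i)\,w/R_i)=O(2^iNw/R_0).
\]
Also, $P_{R_i,r}(u_*)=O(4^iw/R_0)$ and $2^i\leq N$. So every counter of
stage $i$ can be given width $O(2^iNw/R_0)$. The stage has
$2^iR_{i-1}=4R_0/2^i$ short sums, and so it costs $O(Nw\log\ell)$ gates.
All $h$ stages cost $O(Nw\log^2\ell)$ gates.

After stage $h$, the blocks are singletons, $R_h=2F$ and
$\Delta_h=O(w/F)$. For each $b$, Proposition \ref{merge}(2) gives, with
$O(w\log^2\ell)$ gates, a counter that equals $u_b+\Delta_h$ if $b$ is
selected. The coefficient of $j$ in $\Delta_h$ is at most
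$8w/R_0+20LN\leq w/F$. We add the missing multiple of $j$, the clock
$\kappa_{b,b}$ and, for each $a\neq b$, the counter
\[
\kappa_{a,b}-\sum\{f_i(\kappa_{a,b})\colon 1\leq i\leq h,\ a\in B_i(b)\}.
\]
This is a short sum of width $O(w)$. The result, $E'_b$, has the
asserted value if $b$ is selected. Finally, we set
\[
E_b=\min\Bigl(E'_b,\ \hat u_b+\sum_{a\in A}\kappa_{a,b}+(w/F-L)j+Lp_b\Bigr).
\]
If $b$ is not selected, the second argument is at most the asserted
bound, because $\hat u_b\leq u_b$. If $b$ is selected, it is at least
that bound, because $\hat u_b+L\geq u_b$. \qed
\end{proof}

\section{Slots and bids}\label{bids}

We now decide which elements share a device and which of them gets it.
Let $G$ be a set of $g$ elements. Each $a\in G$ has a budget
$t_a\leq t$, and we want every element with a full budget to win some
device by a clear margin. The budgets will consist of ones from the
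input, so the circuit must preserve their total. In the next result, $g$
and $t$ are powers of 2 between $\ell^{20}$ and $2^\ell$, and
\[
\mu=t/(256\,\ell^8).
\]

\begin{proposition}\label{auction}
There is a family of $N$-element subsets of $G$, called {\em slots},
with every element in exactly $64$ slots, and there is a circuit of size
$O(gt\ell^9)$ with the following properties. It maps counters
$t_a\leq t$, $a\in G$, to counters $\bid_{s,a}$, for slots $s$ and
$a\in s$, and to further counters of total width $O(gt\ell^8)$. Its
outputs sum to $\sum_at_a$. If at most $g/\ell^{19}$ of the $t_a$ are
nonzero, then:
\begin{enumerate}
\item Every bid is at most $64\ell\mu$.
\item If $t_a=t$, then there is a slot $s\ni a$ such that
$\bid_{s,a}\geq\bid_{s,b}+\mu$ for every $b\in s\setminus\{a\}$.
\end{enumerate}
\end{proposition}
\begin{proof}
{\em The slots.} Let $D=N^2$ and $V=g/D$. We identify $G$ with the edges
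of a union of $D$ independent random perfect matchings between two sets
of $V$ vertices. Let $1\leq r\leq V/(33D^2)$. The probability that some
$r$ vertices span at least $2r$ edges is at most
\[
\binom{2V}{r}\binom{rD}{2r}\Bigl(\frac rV\Bigr)^{2r}
\leq\Bigl(\frac{\mathrm{e}^3D^2r}{2V}\Bigr)^r\leq3^{-r}.
\]
These bounds sum to less than 1, and $2g/\ell^{19}\leq V/(33D^2)$. So we
can fix a multigraph in which any $r\leq2g/\ell^{19}$ vertices span at
most $2r$ edges. We identify the $D$ edges at each vertex with the
points of the affine plane over the field with $N$ elements. The slots
at that vertex are the lines in 32 fixed directions.

{\em A real-valued process.} Let $\rho_a=t_a/t$. For a vector $y\geq0$
indexed by the vertices, and an edge $a$ with ends $v$ and $v'$, let
\[
\sigma_{v,a}(y)=\med\bigl(0,\ (y_{v'}-y_v+\rho_a)/2,\ \rho_a\bigr).
\]
Then $\sigma_{v,a}(y)+\sigma_{v',a}(y)=\rho_a$. The function
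\begin{equation}\label{top}
y_v+\sigma_{v,a}(y)=\med\bigl(y_v,\ (y_v+y_{v'}+\rho_a)/2,\ y_v+\rho_a\bigr)
\end{equation}
is 1-Lipschitz in $y$ for the maximum norm. Let $\beta=1/(D\ell+1)$ and
\[
\Phi(y)_v=\frac{1-\beta}{D}\sum_{a\ni v}\bigl(y_v+\sigma_{v,a}(y)\bigr).
\]
The map $\Phi$ is a contraction with ratio $1-\beta$. From now on,
$y\geq0$ is its fixpoint. The fixpoint equation says that the {\em load}
$\sum_{a\ni v}\sigma_{v,a}(y)$ of a vertex $v$ equals $y_v/\ell$.

Assume that at most $g/\ell^{19}$ of the $t_a$ are nonzero, and let
$\Lambda_z=\{v\colon y_v\geq z\}$. Every vertex in $\Lambda_1$ is an end
of an edge with $t_a>0$, so $|\Lambda_1|\leq2g/\ell^{19}<2^\ell$. If
$\sigma_{v,a}(y)>0$, then $y_{v'}>y_v-1$. So the whole load of
$\Lambda_z$ comes from edges inside $\Lambda_{z-1}$, and each of them
contributes at most 1. For $z\geq4\ell$, it follows that
$4|\Lambda_z|\leq2|\Lambda_{z-1}|$. Hence, $\Lambda_{5\ell}$ is empty.
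Thus, every $y_v$ is less than $5\ell$ and every load is less than 5.

{\em The circuit.} Let $T=\ell^8$ and $W=t/T=256\mu$. We split each
$t_a$ into $T$ shares, one for each of $T$ rounds. We keep a counter
$q_{v,a}$, initially 0, for every edge $a$ and each of its ends $v$. In
a round, an edge $a$ with ends $v$ and $v'$, current share $d$, and
counters $q=q_{v,a}$ and $q'=q_{v',a}$ computes
\begin{align*}
o_{v,a}&=\med(q,\ \lceil(q+q'+d)/2\rceil,\ q+d),\\
o_{v',a}&=\med(q',\ \lfloor(q+q'+d)/2\rfloor,\ q'+d).
\end{align*}
These two counters sum to $q+q'+d$. In every round but the last, each
vertex then forms $o_v=\sum_{a\ni v}o_{v,a}$, outputs
$\lfloor\beta o_v\rfloor$, and splits $o_v-\lfloor\beta o_v\rfloor$ into
$D$ shares, which are the new $q_{v,a}$. Both expressions are
nondecreasing in $o_v$. After the last round, we split $o_{v,a}$ into 32
shares, which are the bids of $a$ in its slots at $v$. Every step
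preserves the total.

After $i<T$ rounds, we have $|q_{v,a}-W\Phi^i(0)_v|\leq3i$. Indeed,
$|d-W\rho_a|\leq1$, so by (\ref{top}) the step at an edge increases the
error by at most 1. The two roundings at a vertex increase it by at most
2. Since $\Phi^i(0)_v\leq i$, every $q_{v,a}$ is $O(t)$. So a round
costs $O(gt\ell)$ gates and outputs counters of total width $O(gt)$.
This gives the asserted size and width.

{\em The bids.} The distance from $\Phi^{T-1}(0)$ to $y$ is at most
$5\ell(1-\beta)^{T-1}\leq5\ell\mathrm{e}^{-\ell/2}$. As
$W\geq\ell^{12}$, in the last round
\[
|o_{v,a}-W(y_v+\sigma_{v,a}(y))|\leq3T+5\ell\mathrm{e}^{-\ell/2}W\leq W/32 .
\]
So each bid is at most $(5\ell+2)W/32+1\leq\ell W/4$, which is (1).

If $t_a=t$, then $\sigma_{v,a}(y)\geq1/2$ for an end $v$ of $a$. Fewer
than 20 edges $b$ at $v$ have $\sigma_{v,b}(y)\geq1/4$, and each of
them, other than $a$, lies on just one line through $a$. So one of the
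32 slots at $v$ that contain $a$ contains no other such edge. For every
other $b$ in this slot, $o_{v,a}-o_{v,b}\geq3W/16$. The bids then differ
by at least $3W/512-2\geq\mu$, which is (2). \qed
\end{proof}

\section{Balancing groups of counters}\label{balancing}

We now put the transfer circuits and the bids together. Let $g\geq w$
and $m\geq w$ be powers of 2 with $n=gm\leq2^\ell$, and let
\[
\lambda=m/w,\qquad t=m/\ell^9,\qquad F_1=\ell^{34},\qquad F_2=\ell^{21}.
\]
Each element $a\in G$ is now a {\em group} of $\lambda$ counters
$v_{a,i}$, $0\leq i<\lambda$, of width $w$. Our goal is to bring every
counter down to about the average of its group. Unlike in Proposition
\ref{smooth}, we allow no exceptions.

The clocks are cut out of the counters themselves. We color the positive
integers periodically, with period $M=F_1+64NF_1/F_2+64N$. In each
period, $F_1$ integers get a first color, $64NF_1/F_2$ integers get a
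second color, and each of the other $64N$ integers gets a color of its
own. We denote the numbers of integers of these colors in $(0,v]$ by
$\bulk(v)$, $c(v)$ and $\kappa_1(v),\ldots,\kappa_{64N}(v)$. They are
nondecreasing in $v$ and sum to $v$. For $q=\lfloor v/M\rfloor$ and
every $r$,
\begin{equation}\label{colors}
\bulk(v),\ \ F_1\kappa_r(v),\ \ \frac{F_2}{64N}\,c(v)
\ \ \in\ [\,qF_1,(q+1)F_1].
\end{equation}
We write $U_a=\sum_i\bulk(v_{a,i})$. Computing all the sums $U_a$
directly would be too expensive.

\begin{theorem}\label{balance}
There is a circuit of size $O(n\log^2\ell)$ with the following
properties. Its inputs are counters $v_{a,i}\leq w$, $t_a\leq t$ and
$e_a\leq m/\ell$. Its outputs are counters $v'_{a,i}$ and {\em spare}
counters of total width $O(n/\ell)$. Assume that
\begin{enumerate}
\item at most $g/\ell^{19}$ of the $t_a$ are nonzero, and
\item for every $a$, we have $e_a\leq U_a$, and $e_a=U_a$ or $t_a=t$.
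\end{enumerate}
Then the outputs sum to $\sum_{a,i}v_{a,i}+\sum_at_a$, and
$v'_{a,i}\leq U_a/\lambda+w/\ell$ for all $a$ and $i$.
\end{theorem}
\begin{proof}
{\em Selectors.} We apply Proposition \ref{auction} to the $t_a$. This
costs $O(n)$ gates, and we declare its further outputs spare. In each
slot $s$, two passes of comparisons (a minimum and a maximum each)
separate the two largest bids from the others. The others are spare, and
$H_s$ is the sum of the two largest. So the $H_s$ and the spare counters
sum to $\sum_at_a$, and the spare counters have total width $O(n/\ell)$.

Let $\tau=\mu/(N\lambda)=w/(256\,\ell^{20})$ and
$h_s=\lfloor H_s/(N\lambda)\rfloor\leq128\ell\tau$. For each of the two
{\em phases} $\vph\in\{0,\tau/2\}$, let
$\ver_\vph(y)=\lfloor(y+\vph)/\tau\rfloor$. For every pair $(s,\vph)$,
we define
\[
j=\ver_\vph(h_s),\qquad
p_a=\med\bigl(j,\ \ver_\vph(\lfloor2\,\bid_{s,a}/(N\lambda)\rfloor),\ j+1\bigr).
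\]
We have $j\leq128\ell<J$. If $p_a=j+1$, then $2\,\bid_{s,a}>H_s$, so the
bid of $a$ is strictly the largest in $s$. Thus, we have defined a
selector on $s$. If $t_a=t$, then in some slot
$2\,\bid_{s,a}\geq H_s+\tau N\lambda$, and $a$ is selected there in both
phases.

{\em Clocks.} For a fixed $a$, there are $64N$ pairs $(s,b)$ with
$a,b\in s$. We index the counters $\kappa_r(v_{a,i})$ by these pairs and
write them as $\kappa^{s,i}_{a,b}$. By (\ref{colors}), they are
$F_1$-clocks for $\bulk(v_{a,i})$, since $F_1\leq w/(2F_1\ell^9)$. Let
\[
K_b^s=\sum_{a\in s}\sum_i\kappa^{s,i}_{a,b},\qquad
K_b=\sum_{s\ni b}K_b^s\leq64N\lambda\cdot\frac{3w}{F_1}=\frac{192\,m}{\ell^{31}} .
\]
Let $u_{b,i}\leq2w$ be the $i$-th of the $\lambda$ shares of the integer
$U_b+K_b$. The circuit computes $K^s_b$ and $K_b$, but not $u_{b,i}$.

Next, we split $\sum_ic(v_{a,i})$ into $64N\lambda$ shares, and we write
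them as $\chi^{s,i}_{a,b}$. By (\ref{colors}),
\[
|u_{a,i}-F_2\chi^{s,i}_{a,b}|\leq1+K_a/\lambda+F_1+F_2\leq w/(2\ell^{30}).
\]
So $\chi^{s,i}_{a,b}$ is an $F_2$-clock for $u_{a,i}$. The long sums
used for the clocks have total width $O(n/\ell)$ and cost $O(n)$ gates.

{\em Targets.} We split $H_s$ into $N\lambda$ shares
$\pi^s_{b,i}\in\{h_s,h_s+1\}$, for $b\in s$ and $0\leq i<\lambda$. We
compute
\[
\Pi^s_{b,i}=\sum_{a\in s}\chi^{s,i}_{a,b}+\pi^s_{b,i}=O(w/\ell^{18}).
\]
The outputs will be
\begin{equation}\label{target}
v'_{b,i}=u_{b,i}+\sum_{s\ni b}\Pi^s_{b,i}.
\end{equation}
When we sum (\ref{target}) over $b$ and $i$, every $U_b$, every clock
and every share of every $H_s$ occurs exactly once. So the sum is
$\sum_{a,i}v_{a,i}+\sum_sH_s$, as required. The bounds on $K_b$ and
$\Pi^s_{b,i}$ give $v'_{b,i}\leq U_b/\lambda+w/\ell$.

It remains to compute (\ref{target}). We will build 129 {\em candidates}
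for it, such that none exceeds it and at least one equals it. The output
is their maximum. The first candidate is (\ref{target}) with $u_{b,i}$
replaced by the $i$-th share of $e_b+K_b$, a long sum of width
$O(m/\ell)$. It does not exceed (\ref{target}), and it is exact if
$e_b=U_b$.

{\em The shared sum.} Let us fix a pair $(s,\vph)$ and its selector. For
each $i$, we apply Proposition \ref{gather}, with $F=F_1$, to the
counters $\bulk(v_{a,i})$, $a\in s$, and the clocks
$\kappa^{s,i}_{a,b}$. We also apply (\ref{switch}), with
$d=m/\ell^{30}$, to the counters $y_b=\sum_{s'\ni b,\,s'\neq s}K_b^{s'}$,
$b\in s$. We add these $\lambda+1$ results and $(m-d)j$. If some element
is selected, we obtain $U_*+K_*+4mj$. The $i$-th of the $\lambda$ shares
of this counter is $u_{*,i}+4wj$. We give it to the circuit of
Proposition \ref{scatter}, with $F=F_2$ and the clocks
$\chi^{s,i}_{a,b}$. Writing $\gamma=w/F_2\leq\tau/4$, we obtain counters
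\[
E_{b,i}\leq u_{b,i}+\sum_{a\in s}\chi^{s,i}_{a,b}+\gamma j,
\]
with equality if $b$ is selected.

The two propositions cost $O(\lambda Nw\log^2\ell)=O(Nm\log^2\ell)$
gates. The long sums have total width $O(Jm+NJd)=O(Jm)$, so they cost
$O(Jm\ell)=O(Nm)$ gates. There are $128g/N$ pairs $(s,\vph)$. Hence, the
total cost is $O(n\log^2\ell)$.

{\em Absorbing the version.} The term $\gamma j$ does not occur in
(\ref{target}), and we charge it to $\pi=\pi^s_{b,i}$. Let
\[
\psi(y)=\min\{y'-\gamma\,\ver_\vph(y')\colon y'\in\mathbb{N},\ y'\geq y\}.
\]
This function is nondecreasing. It is non-negative, because
$y'\geq(\tau/2)\,\ver_\vph(y')$. The candidate given by $(s,\vph)$ is
\[
E_{b,i}+\psi(\pi)+\sum_{s'\ni b,\ s'\neq s}\Pi^{s'}_{b,i}.
\]
Since $\pi\geq h_s$, we have $\psi(\pi)\leq\pi-\gamma j$. So the
candidate does not exceed (\ref{target}).

Finally, let $t_b=t$, and let $s$ be a slot in which $b$ is selected in
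both phases. The interval $(h_s,h_s+\gamma+1]$ contains at most one
multiple of $\tau/2$. So one of the phases satisfies
$\ver_\vph(h_s+\gamma+1)=\ver_\vph(h_s)=j$. In this phase, if
$\ver_\vph(y')=j+q$ and $q\geq1$, then
\[
y'\geq h_s+\gamma+2+(q-1)\tau\geq\pi+q\gamma .
\]
It follows that $\psi(\pi)=\pi-\gamma j$, and the candidate is exact. By
assumption (2), every output therefore has an exact candidate. Each
candidate is a short sum of width $O(w)$, so forming the candidates and
their maxima costs $O(n\log\ell)$ gates. \qed
\end{proof}

\section{Monotone circuits for mc-atoms}\label{main}

We first count the ones in a sparse input. It is essential that the
recursive calls have only $n$ inputs in total, since any constant factor
lost at each level would add up to a power of $\log n$.

\begin{theorem}\label{count}
Let $n$ be a power of $4$ with $\ell\leq n\leq2^\ell$. A circuit of size
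$O(n\log^3\ell)$ maps $x\in\{0,1\}^n$ to the counter $\min(|x|,n/\ell)$.
\end{theorem}
\begin{proof}
We fix $\ell$ and denote the least size of such a circuit by $n\,C(n)$.
If $n\leq w^4$, one short sum gives $C(n)=O(\log\ell)$. Let $n>w^4$, and
let $m$ be the least power of 4 with $m^2\geq nw$. Then
$w\leq m\leq2\sqrt{nw}\leq n^{3/4}$. With $g=n/m$ and the notation of
Section \ref{balancing}, we have $w\leq g\leq\lambda$. We will show that
\[
C(n)\leq C(m)+O(\log^2\ell).
\]
As $\log n\leq\ell$, the recursion has $O(\log\ell)$ levels, and the
theorem follows.

It is enough to compute $|x|$ when $|x|\leq n/\ell$. Indeed, every other
input dominates one with exactly $n/\ell$ ones, and the circuit is
monotone. We proceed in five steps. Each step preserves the total and
{\em sets aside} counters of total width $O(n/\ell)$.

{\em Step 1.} We apply Proposition \ref{smooth}. From each resulting
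counter $v$ we set aside $\min(v,w/\ell)$ and keep the rest. The average
of these counters is at most $w/\ell$, so what we keep sums to at most
$n/\ell^{27}$. We arrange it into $g$ groups of $\lambda$ counters
$x_{a,i}$, and write $X_a=\sum_ix_{a,i}$.

{\em Step 2.} We compute $B_a=\sum_i\lfloor x_{a,i}/\ell\rfloor$, a long
sum of width $m/\ell$, and we keep
$v_{a,i}=x_{a,i}-\lfloor x_{a,i}/\ell\rfloor$. We take two budgets,
\[
t_a=\med(0,\ B_a-t,\ t),\qquad t'_a=\med(0,\ B_a-2t,\ t),
\]
and set aside $B_a-t_a-t'_a$. All three are nondecreasing functions of
$B_a$. If either budget is nonzero, then $X_a\geq\ell t=m/\ell^8$. This
happens for at most $g/\ell^{19}$ groups. We call a group {\em heavy} if
$B_a\geq3t$, that is, if $t_a=t'_a=t$. If $a$ is not heavy, then
\[
U_a\leq X_a\leq\ell(3t+\lambda)\leq m/\ell .
\]

{\em Step 3.} For each $a$, the counters $\bulk(v_{a,i})$ have at most
$m$ wires in total. We pad them with zeros and compute
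$e_a=\min(U_a,m/\ell)$ recursively, with $n\,C(m)$ gates for all groups.
The assumptions of Theorem \ref{balance} hold for $v_{a,i}$, $t_a$ and
$e_a$, and we apply it. We set aside its spare counters and all counters
$\min(v'_{a,i},2w/\ell)$. What remains of $v'_{a,i}$ is a counter
$y_{a,i}\leq w$, and it is zero unless $a$ is heavy.

{\em Step 4.} Let $\mathbb{F}$ be the field with $g/\ell$ elements, and
let $\Xi\subseteq\mathbb{F}$ have $\ell$ elements. We identify the
groups with the pairs $(\xi,\eta)\in\Xi\times\mathbb{F}$. We give each
index $i$ a label $z_i\in\mathbb{F}$, using each label $\lambda\ell/g$
times. For each $i$, we partition the counters $y_{a,i}$ into {\em
cells} according to the value of $\eta+\xi z_i$. Each cell has $\ell$
members. Two distinct groups meet in a cell for at most one label.

In a cell with members $y_1,\ldots,y_\ell$, we set aside $\max_ry_r$ and
replace each $y_r$ by $y'_r=\min(y_r,\max_{r'<r}y_{r'})$, with $y'_1=0$.
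This is a chain of comparisons, so it preserves the total. All cells
together cost $O(n)$ gates and set aside width $n/\ell$. A new counter
$y'_{a,i}$ is nonzero only if $a$ is heavy and meets another heavy group
in that cell. For a fixed $a$, this happens for at most
$(g/\ell^{19})(\lambda\ell/g)$ indices $i$. Hence,
$\sum_iy'_{a,i}\leq m/\ell$ for {\em every} group $a$.

{\em Step 5.} We apply Theorem \ref{balance} again, to the counters
$y'_{a,i}$, the budgets $t'_a$ and $e_a=0$. Its assumptions hold, since
a heavy group has $t'_a=t$ and every other group has only zero counters
$y'_{a,i}$. All the balanced counters are now at most $2w/\ell$. We set
them aside, together with the spare counters.

The counters set aside sum to $|x|$ and have total width $O(n/\ell)$.
One long sum adds them with $O(n)$ gates. \qed
\end{proof}

An arbitrary threshold reduces to two sparse counts, one of ones and one
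of zeros. This gives our main result.

\begin{theorem}\label{majority}
Let $|X|=n\geq4$ and $1\leq k\leq n$. The mc-atom $kX$ has a monotone
circuit of size $O(n(\log\log n)^3)$. In particular, so does majority.
\end{theorem}
\begin{proof}
By padding with zeros, we may assume that $n$ is a power of 4. Let
$\ell$ be the least power of 2 with $\ell\geq\max(\ell_0,\log n)$. If
$n<w$, one short sum suffices. Otherwise, we apply Proposition
\ref{smooth} and set $\theta=\lfloor k/q\rfloor\leq w$. Let
\[
S^+=\sum_i\max(v_i-\theta,0),\qquad S^-=\sum_i\max(\theta-v_i,0).
\]
Thus, $S^-$ is the number of zeros among the first $\theta$ wires of the
counters $v_i$, and $S^+$ is the number of ones among their other wires.

Let $|x|\in\{k-1,k\}$. Then $|x|/q$ is within 1 of $\theta$, and so
$S^+$ and $S^-$ are at most $n/\ell^{27}+q\leq n/\ell$. We compute $S^+$
by Theorem \ref{count}. Next, we exchange AND with OR, and 0 with 1, in
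the circuit of that theorem. The $r$-th output of the new circuit
asserts that its input has fewer than $r$ zeros. We apply it to the
first $\theta$ wires of all the $v_i$, padded with ones. Its outputs, in
reverse order, form the counter $n/\ell-S^-$. With $O(n)$ more gates we
obtain
\[
n/\ell+S^+-S^-=n/\ell+|x|-\theta q .
\]
The wire of this counter with number $n/\ell+k-\theta q$ is 0 when
$|x|=k-1$ and 1 when $|x|=k$. Being monotone, it computes $kX$ on all
inputs. \qed
\end{proof}

For thresholds near either end, the bound depends only on the distance
from that end.

\begin{corollary}\label{smallk}
Let $|X|=n$, $1\leq k\leq n$ and $\bar k=\max(4,\min(k,n-k+1))$. The
mc-atom $kX$ has a monotone circuit of size $O(n(\log\log\bar k)^3)$.
\end{corollary}
\begin{proof}
Exchanging AND with OR, and 0 with 1, turns a circuit for threshold $k$
into one for threshold $n-k+1$. So we may assume that $k\leq n-k+1$. Let
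$k_0=\max(k,\ell_0)$, let $m$ be the least power of 4 with
$m\geq k_0^2$, and let $\ell$ be the least power of 2 with
$\ell\geq\max(\ell_0,\log m)$. Then $\ell\leq k_0$, so $m/\ell\geq k$.
Also, $\log\ell=O(\log\log\bar k)$.

The case $n<4$ is trivial, and for $4\leq n\leq m$ we use Theorem
\ref{majority}. Otherwise, we divide the input into at most $2n/m$
blocks of $m$ bits, padding with zeros. By Theorem \ref{count}, we count
the ones in each block up to $k$. We add the results one at a time and
truncate each partial sum at $k$. Each addition costs
$O(k\log(2k))=O(m)$ gates. \qed
\end{proof}

\section{Mc-atoms and normal Horn programs}\label{horn}

A monotone circuit can be read as a normal Horn program. Hence, our
bounds carry over to definitions of mc-atoms by ordinary clauses.

\begin{corollary}\label{program}
Let $kX$, $n$ and $\bar k$ be as in Corollary \ref{smallk}. There are an
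atom $o$ and an acyclic normal Horn program $P$ with
$O(n(\log\log\bar k)^3)$ clauses, each with at most two atoms in the
body and with its head outside $X$, such that for every $M\subseteq X$,
the least model of $P\cup M$ contains $o$ if and only if $M\models kX$.
\end{corollary}
\begin{proof}
We introduce a new atom for each gate and each constant. A gate
$c=a\wedge b$ gives the clause $c\lar a,b$. A gate $c=a\vee b$ gives the
clauses $c\lar a$ and $c\lar b$. The constant 1 gives a fact. By
induction along the circuit, the least model of $P\cup M$ consists of
the wires that are 1 on the input $M$. We take the output wire as $o$.
\qed
\end{proof}

If we read $P$ as a set of propositional clauses and add the unit clause
$\neg o$, we obtain a CNF encoding, of the same size, of the constraint
that fewer than $k$ atoms of $X$ are true. Unit propagation on it finds
a conflict as soon as $k$ of these atoms are set to true.

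\section{Discussion}\label{disc}

Our results separate majority from two problems with which it has shared
its best monotone circuits. Sorting $n$ bits by a monotone circuit takes
$\Theta(n\log n)$ gates \cite{ls74,aks83}, and selecting the larger half
of $n$ items by a comparator network takes $\Theta(n\log n)$ comparators
\cite{ale69,aks83}. By Theorem \ref{majority}, a single threshold is
cheaper than both by a factor of $\Omega(\log n/(\log\log n)^3)$. The
bound for networks does not apply to our circuits, because they copy
counters and follow several derivations at once. The bound for sorting
does not apply, because Theorem \ref{count} yields only the first
$n/\ell$ thresholds.

Several questions remain. First, we have not determined the exact order
of the monotone complexity of majority. The three factors of
$\log\log n$ in our bound come from the levels of the recursion, from
the stages in Proposition \ref{scatter} and the steps in Proposition
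\ref{smooth}, and from the cost of a short sum. We do not know whether
any of them can be avoided.

Next, our construction is purely asymptotic. Its constants are far too
large for practical use, and the multigraph in Proposition \ref{auction}
is chosen at random. An explicit family of graphs of polylogarithmic
degree with the same sparsity property would make the circuits explicit.

Finally, the encoding in Section \ref{horn} detects conflicts, but we do
not claim that it propagates every implied literal. For large $k$, the
smallest known encodings with that stronger property have $O(n\log k)$
clauses \cite{kps26}. It would be interesting to know whether shared
sums can reduce that bound as well.

\end{document}
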